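# Canonical L-packets for GSp(2n) and GSO(2n), and the Fargues–Scholze parameters of symplectic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Xu constructed the tempered L-packets of the quasi-split $p$-adic groups $\mathrm{GSp}_{2n}$ and $\mathrm{GSO}_{2n}$, up to a character twist and an outer automorphism. We remove both ambiguities, attach a canonical L-parameter to each packet, and extend the packets and their stability to all inner forms. The main step is to prove that the Fargues–Scholze parameters of $\mathrm{Sp}_{2n}$ are the semisimplifications of Arthur's, for every $n$ and every $p$-adic field. We deduce this from a reducibility criterion for parabolic induction that holds for all semisimple groups.

## 1. Introduction

Let $F$ be a finite extension of $\mathbb Q_p$, with residue field of order $q$. Let $G$ be $\mathrm{Sp}_{2n}$ or a quasi-split $\mathrm{SO}_{2n}$. Let $H$ be the corresponding group $\mathrm{GSp}_{2n}$ or $\mathrm{GSO}_{2n}$, and let $\mathbf p:{}^LH\to{}^LG$ be the projection. Let $\theta$ be the identity in the symplectic case, and the outer automorphism coming from $\mathrm O_{2n}$ in the orthogonal case.

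Write $\Phi(H)$ for the set of $\widehat H$-conjugacy classes of bounded parameters $\phi:W_F\times \mathrm{SL}_2\to{}^LH$. Put
$$\phi^{ss}(w)=\phi(w,d_w),\qquad d_w=\mathrm{diag}(|w|^{1/2},|w|^{-1/2}).$$
Fix $\ell\ne p$ and an isomorphism $\Lambda=\overline{\mathbb Q}_\ell\cong\mathbb C$. For an irreducible representation $\pi$ of a reductive group over $F$, let $\Theta_\pi$ be its character and $\varphi_\pi$ its semisimple Fargues–Scholze parameter [FS].

### Known results

The main theorem of Xu [X18, Theorems 1.2 and 4.6] partitions the $\theta$-orbits of tempered representations of $H(F)$ into stable packets lying above Arthur's packets for $G$. It has three limitations.

* The packet above a parameter of $G$ is specified only up to twist, and no parameter of $H$ is attached to it [X18, Remark 4.7(1)].
* For $\mathrm{GSO}_{2n}$, only the $\theta$-symmetrized character is shown to be stable.
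* The group must be quasi-split.

Xu later matched packets with parameters compatibly with endoscopy [X25], but that matching depends on choices and is not canonical. A canonical correspondence is known in low rank, notably for $\mathrm{GSp}_4$ [GT]. For $p>2$, Masuzawa [Mas] transferred Xu's discrete packets of $\mathrm{GSp}_{2n}$ to the inner form, without attaching parameters to them.

The parameter $\varphi_\pi$ is known to agree with the classical one in the following cases:

* $\mathrm{GL}_n$ and its inner forms [FS, HKW];
* $\mathrm{GSp}_4$ and $\mathrm{Sp}_4$, with restrictions on $F$ [Ham];
* unitary and special orthogonal groups, by Peng [Pe] under unramifiedness hypotheses, and in greater generality by Daniels–van Hoften–Kim–Zhang [DHKZ] and Shen–Wu [SW].

These comparisons rest on the cohomology of Shimura varieties. Cotner–Feng [CF] give a local comparison with Kaletha's explicit parameters, which are not known to agree with Arthur's in general. To my knowledge, the comparison for $\mathrm{Sp}_{2n}$ with $n\ge3$ has remained open.

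### New results

**Theorem A.** Let $H'$ be an inner twist of $H$, possibly $H$ itself. There is no restriction on $n$ or $p$.

1. For each irreducible tempered representation $\pi$ of $H'(F)$ there is a unique $\phi_\pi\in\Phi(H)$ with $\phi_\pi^{ss}=\varphi_\pi$. The map $\pi\mapsto\phi_\pi$ commutes with twisting by unitary characters. The representation $\pi$ is a discrete series if and only if $\phi_\pi$ is discrete. Each fibre $\Pi_\phi(H')$ is finite, and it is nonempty if and only if $\phi$ is relevant for $H'$.

2. The character $\Theta_\phi=\sum_{\pi\in\Pi_\phi(H)}\Theta_\pi$ is stable. Passing to $\theta$-orbits maps $\Pi_\phi(H)$ bijectively onto one of Xu's packets above $\mathbf p\circ\phi$. This defines a bijection from $\Phi(H)/\theta$ onto the set of Xu's packets.

3. There are unique real numbers $m(\pi)>0$ such that
$$\sum_{\pi\in\Pi_\phi(H')}m(\pi)\Theta_\pi(\gamma')=e(H')\,\Theta_\phi(\gamma)$$
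for all matching strongly regular $\gamma'\in H'(F)$ and $\gamma\in H(F)$. Here $e(H')$ is the Kottwitz sign. As $\phi$ runs over the relevant parameters, the left sides form a basis of the stable tempered virtual characters of $H'(F)$.

By part 2 and [X18, Proposition 4.4], the packet $\Pi_\phi(H)$ is in bijection with the characters of the component group $\mathcal S_\phi$.

For an irreducible representation $\pi$ of $G(F)$, let $\phi_\pi^A$ be Arthur's parameter [A13], extended to non-tempered $\pi$ by the Langlands classification. It is defined up to $\theta$. Let $\mathrm{std}$ be the standard orthogonal representation of ${}^LG$.

**Theorem B.** For every irreducible smooth representation $\pi$ of $G(F)$,
$$\mathrm{std}\circ\varphi_\pi\cong\mathrm{std}\circ(\phi^A_\pi)^{ss}.$$

The new case is $G=\mathrm{Sp}_{2n}$. The proof treats $\mathrm{SO}_{2n}$ at the same time. It rests on the following criterion, in which $i_P$ denotes normalized induction.

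**Theorem C.** Let $G$ be any connected semisimple group over $F$, and let $P=MN$ be a maximal proper parabolic subgroup. Let $\tau$ be an irreducible supercuspidal representation of $M(F)$ with $w\tau\cong\tau$ for some $w\in N_{G(F)}(M)\smallsetminus M(F)$.

Let $\varphi$ be the composite of $\varphi_\tau$ with ${}^LM\subset{}^LG$, and let $S$ be its centralizer in $\widehat G$. If $\mathrm{Ad}(S)$ preserves the line $\mathfrak z=\mathrm{Lie}\,Z(\widehat M)^{W_F}$, then $i_P\tau$ is reducible.

**Scope.** Theorems A and B use Arthur's classification, and so have the same dependence on [A13] as Xu's theorem. Theorem C does not use it.

Xu's endoscopic character identities hold for our packets modulo $\theta$, by Theorem A(2). I do not prove that endoscopic transfer respects the canonical parameters exactly, as opposed to up to a twist and $\theta$. Nor do I prove that the $m(\pi)$ are integers, which [Mas] shows in the cases treated there.

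**Credit for ideas.** Reading a parameter off from reducibility is Mœglin's method of Jordan blocks. Peng [Pe] used $\varphi_\pi$ to remove the $\theta$-ambiguity for $\mathrm{SO}_{2n}$. Lemma 3.1 is the standard compatibility of Hecke and parabolic functors, going back to [BG], and its proof follows that of [FS, Theorem IX.7.2].

## 2. Properties of Fargues–Scholze parameters

We use the following results throughout. Other quoted results are stated where they are needed.

**(FS)** [FS, Theorem I.9.6]. The map $\pi\mapsto\varphi_\pi$ is compatible with twists, central characters, products, normalized parabolic induction, and homomorphisms inducing an isomorphism of adjoint groups. For tori and $\mathrm{GL}_n$ it is the semisimplification of the usual correspondence.

Hansen [Han] proved that excursion operators preserve stable virtual characters and commute with transfer to extended pure inner forms. These operators separate any finite set of semisimple parameters. This gives the next two statements.

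**(H1)** If a virtual character $\sum a_\pi\Theta_\pi$ is stable, then so is $\sum_{\varphi_\pi=\varphi}a_\pi\Theta_\pi$, for every $\varphi$.

**(H2)** Let $\Theta$ be a stable tempered virtual character of a quasi-split group. If all constituents of $\Theta$ have parameter $\varphi$, then so do all constituents of its transfer to an extended pure inner form.

## 3. Hecke operators and Jacquet modules

In Sections 3 and 4 the notation is that of Theorem C. Write ${}^LG=\widehat G\rtimes Q$, with $Q$ a finite quotient of $W_F$, and write $|w|=q^{-v(w)}$ for $w\in W_F$.

Since $\varphi$ is semisimple, it has finite image on inertia. Fix $\gamma_1,\dots,\gamma_r\in W_F$ whose images generate $\varphi(W_F)$, with $v(\gamma_1)=1$. Put
$$X=\prod_a\widehat G\gamma_a\subset({}^LG)^r,\qquad X_M=\prod_a\widehat M\gamma_a\subset X,\qquad x=(\varphi(\gamma_a))_a\in X_M .$$
The group $\widehat G$ acts on $X$ by conjugation, and $x$ has stabilizer $S$. The orbit of $x$ is closed, because $\varphi$ is semisimple [Ri].

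Let $\nu$ be the character $\det(\mathrm{Ad}\mid\mathrm{Lie}\,N)$ of $M$. We also view it as a cocharacter of $Z(\widehat M)^Q$. For $u\in\Lambda^\times$ define an unramified character of $M(F)$ and an automorphism of $X_M$ by
$$\chi_u=u^{\mathrm{val}\circ\nu},\qquad t_u\big((y_a)_a\big)=\big(\nu(u)^{v(\gamma_a)}y_a\big)_a .$$
By (FS), the parameter of $\tau\chi_u$ gives the point $t_u(x)$.

The Weyl element fixing $\tau$ inverts the split centre of $M$, so the central character of $\tau$ has finite order. Hence $\tau$ has an admissible lattice $\tau^\circ$ over the ring of integers $\mathfrak o$ of a finite extension of $\mathbb Q_\ell(\sqrt q)$ [Vi, II.4]. We enlarge $\mathfrak o$ when necessary, and put $\tau_k=\tau^\circ/\ell^k$.

### 3.1. The Hecke action

For $R\in\{\Lambda,\mathfrak o,\mathfrak o/\ell^k\}$ put $\mathcal D_G(R)=D_{\rm lis}(\mathrm{Bun}_G,R)$. For torsion $R$ this is the étale derived category. Let $j:[*/G(F)]\to\mathrm{Bun}_G$ be the open stratum of trivial bundles, and let $j_M$ be its analogue for $M$. We recall the following from [FS, Theorem I.5.1 and §§VII.7, IX.2].

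* Sheaves on $[*/G(F)]$ are complexes of smooth representations. The adjoints $j_!$ and $j_*$ of $j^*$ are fully faithful.
* The category $\mathcal D_G(\Lambda)$ has compact generators defined over $\mathbb Z_\ell$. The functors $j^*$ and $j_!$ preserve compact objects.
* Each representation $U$ of $\widehat G$ gives an exact Hecke functor $T_U$. It is monoidal in $U$ and preserves compact objects.
* If $Y$ is a representation of $({}^LG)^I$, restricted to the diagonal $\widehat G$, then $W_F^I$ acts on $T_Y$.

Let $\mathrm{Mor}(U,U')$ be the module of $\widehat G$-equivariant regular maps $f:X\to\mathrm{Hom}(U,U')$, over $\Lambda$ or $\mathfrak o$. Put $I=\{0,\dots,r\}$. Every such $f$ has the form
$$f(y)=\beta\circ(1,y_1,\dots,y_r)\circ\alpha,$$
where $Y$ is a representation of $({}^LG)^I$ and the maps $\alpha:U\to Y$ and $\beta:Y\to U'$ are $\widehat G$-equivariant.

To see this, send $\xi\in U$ to the function $(g_a)\mapsto f(g_1g_0^{-1},\dots,g_rg_0^{-1})g_0\xi$ on $\widehat G\times X$, extended by zero to $({}^LG)^I$. Let $Y$ be the representation these functions generate under right translation, and let $\beta$ be evaluation at $1$. Now define
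$$T_f=T_\beta\circ(1,\gamma_1,\dots,\gamma_r)\circ T_\alpha:\ T_U\longrightarrow T_{U'}.\tag{3.1}$$

The transformation $T_f$ depends only on $f$. It is compatible with sums, composition, tensor products and change of coefficients. This is the spectral action for the free group on $\gamma_1,\dots,\gamma_r$ [FS, Theorem X.1.1 and Propositions X.3.1, X.3.3].

In particular, the ring $\mathcal Z=\mathrm{Mor}(\mathbf 1,\mathbf 1)$ of invariant functions acts on every object, by excursion operators. On representations it acts through the Bernstein centre. By (FS),
$$z\in\mathcal Z\ \text{ acts on }\ i_P(\tau\chi_u)\ \text{ by the scalar }\ z(t_ux).\tag{3.2}$$
We write $T^M$ for the corresponding operators for $M$.

### 3.2. Constant terms

Let $R=\mathfrak o/\ell^k$. The diagram
$$\mathrm{Bun}_G\xleftarrow{\ \mathfrak p\ }\mathrm{Bun}_P\xrightarrow{\ \mathfrak q\ }\mathrm{Bun}_M$$
defines the functor $\mathrm{CT}=\mathfrak q_!\mathfrak p^*$; see [HHS] for the six-functor formalism on these stacks. Let $r_P$ be the normalized Jacquet functor. Write $U=\bigoplus_iU_i$ for the weight decomposition under $\nu$.

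**Lemma 3.1.** There are $u_1,u_2\in q^{\frac12\mathbb Z}$, independent of $R$, such that the following hold for all $A\in\mathcal D_G(R)$.

(a) $j_M^*\mathrm{CT}(A)\cong r_P(j^*A)\otimes\chi_{u_1}$.

(b) The object $\mathrm{CT}(T_UA)$ has a finite filtration whose $i$-th graded piece is a shift of $T^M_{U_i}\mathrm{CT}(A)$. For $f\in\mathrm{Mor}(U,U)$ defined over $\mathfrak o$, the map $\mathrm{CT}(T_f)$ is compatible with the filtration. It induces $T^M_{f\circ t_{u_2}}$ on the graded pieces.

*Proof.* (a) The preimage of $[*/M(F)]$ in $\mathrm{Bun}_P$ is $[*/P(F)]$. Over this locus, $\mathfrak p^*$ is restriction to $P(F)$. The functor $\mathfrak q_!$ takes $N(F)$-coinvariants, twisted by a power of the modulus character $\chi_{1/q}$.

(b) Let $\mathcal H_G,\mathcal H_P,\mathcal H_M$ be the Hecke stacks with legs indexed by $I$. In each case let $h_1$ record the first bundle, and let $h_2$ record the second bundle and the legs. For a representation $Y$ of $({}^LG)^I$ with Satake sheaf $\mathcal S_Y$, we have
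$$T_YA=h_{2!}(h_1^*A\otimes\mathcal S_Y).$$

Consider the map $\mathcal H_P\to\mathcal H_G\times_{h_2,\mathrm{Bun}_G}\mathrm{Bun}_P$. Locally on the base it is the map $\mathrm{Gr}_P\to\mathrm{Gr}_G$ of Beilinson–Drinfeld Grassmannians. By [FS, §VI.3], its target is stratified by the loci $\mathcal H_P^i$ on which the modification has total degree $i$ with respect to $\nu$. Only finitely many strata meet the support of $\mathcal S_Y$. By base change and excision, $\mathrm{CT}(T_YA)$ is filtered with graded pieces
$$(\mathfrak q h_2)_!\big(h_1^*\mathfrak p^*A\otimes\mathcal S_Y|_{\mathcal H_P^i}\big).\tag{3.3}$$

Factor $\mathfrak qh_2$ as
$$\mathcal H_P\xrightarrow{\ g\ }\mathrm{Bun}_P\times_{\mathrm{Bun}_M,h_1}\mathcal H_M\xrightarrow{\ \mathfrak q'\ }\mathcal H_M\xrightarrow{\ h_2\ }\mathrm{Bun}_M\times(\mathrm{Div}^1)^I .$$
The map $g$ is a base change of $[L^+P\backslash\mathrm{Gr}_P]\to[L^+P\backslash\mathrm{Gr}_M]$. Sheaves on the latter stack descend uniquely to $[L^+M\backslash\mathrm{Gr}_M]$, because $L^+N$ is pro-unipotent and acts trivially [FS, Proposition VI.4.1]. Thus $g_!\mathcal S_Y$ is the pullback under $\mathfrak q'$ of the local constant term of $\mathcal S_Y$.

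After a shift on each degree component, the local constant term is compatible with fusion. Under geometric Satake it corresponds to restriction from $\widehat G$ to $\widehat M$. The Weil action on each leg is twisted by $w\mapsto\nu(u_2)^{v(w)}$, for a fixed power $u_2$ of $\sqrt q$ [FS, §§VI.9, IX.7.1].

The projection formula and base change for $\mathfrak q'$ now identify (3.3) with a shift of $T^M_{Y_i}\mathrm{CT}(A)$, carrying this twisted Weil action.

The construction takes place over $(\mathrm{Div}^1)^I$, so it is $W_F^I$-equivariant. Over a geometric point of the diagonal it is functorial in the Satake sheaf, hence in $\widehat G$-equivariant maps. It is therefore compatible with each of the three factors of (3.1). On the graded pieces their composite is $T^M_{f\circ t_{u_2}}$. ∎

The next lemma saves us from tracking sign conventions.

**Lemma 3.2.** We have $u_1u_2=1$.

*Proof.* Let $u\in q^{\frac12\mathbb Z}$, and let $z\in\mathcal Z$ be defined over $\mathfrak o$. Apply Lemma 3.1 with $U=\mathbf 1$ and $A=j_!\,i_P(\tau_k\chi_u)$.

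By (3.2), the operator $z\circ t_{u_2}$ acts on $j_M^*\mathrm{CT}(A)$ by $z(t_ux)$. On the quotient $\tau_k\chi_{uu_1}$ it acts by $z(t_{uu_1u_2}x)$. Since $k$ is arbitrary, these scalars are equal.

Take for $z$ the coefficients of the characteristic polynomial of $\mathrm{Ad}(y_1)$ on $\widehat{\mathfrak g}$. We find that the eigenvalues of $\mathrm{Ad}(\nu(u_1u_2)^mx_1)$ do not depend on $m\in\mathbb Z$. Since $\nu$ has a nonzero weight on $\widehat{\mathfrak g}$, the element $u_1u_2\in q^{\frac12\mathbb Z}$ is a root of unity, hence equals $1$. ∎

**Proposition 3.3.** Work over $\Lambda$. Let $f\in\mathrm{Mor}(U,U)$ satisfy $f(x)=\beta_0\alpha_0$, where $\alpha_0:U\to\mathbf 1$ and $\beta_0:\mathbf 1\to U$ are $\widehat M$-equivariant. Let $A\in\mathcal D_G(\Lambda)$ be compact with $j^*A=0$. Then $T_f$ acts nilpotently on $\mathrm{Hom}(T_UA,\,j_*i_P\tau)$.

*Proof.* The objects $A$ for which the conclusion holds for every shift form a thick subcategory. Apply the exact functor $B\mapsto\mathrm{cone}(j_!j^*B\to B)$ to integral compact generators. This reduces us to the case $A=A^\circ\otimes\Lambda$, with $A^\circ\in\mathcal D_G(\mathfrak o)$ compact and $j^*A^\circ=0$.

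After enlarging $\mathfrak o$ and rescaling, we may assume that $U,f,\alpha_0,\beta_0$ are defined over $\mathfrak o$. Put $d=\dim U$, $A_k=A^\circ\otimes^L\mathfrak o/\ell^k$, and $C_k=j_{M*}(\tau_k\chi_{u_1})$.

The ring of $\widehat M$-equivariant maps $X_M\to\mathrm{End}(U)$ acts on
$$E_k=\bigoplus_m\mathrm{Hom}\big(T^M_U\mathrm{CT}(A_k),\,C_k[m]\big).$$
The constant map $\beta_0\alpha_0$ acts by zero. Indeed, its action factors through the groups $\mathrm{Hom}(\mathrm{CT}(A_k),C_k[m])$, which vanish by Lemma 3.1(a).

Put $\eta=f\circ t_{u_2}-\beta_0\alpha_0$. By Lemma 3.2, $\eta$ vanishes at $t_{u_1}x$. By Cayley–Hamilton,
$$\eta^d=\sum_{i=1}^dz_i\eta^{d-i},$$
where the $z_i$ are integral invariant functions on $X_M$ vanishing at $t_{u_1}x$. The $z_i$ kill $\tau\chi_{u_1}$, hence its lattice, hence $C_k$. So $\eta^d$ kills $E_k$, and therefore $(f\circ t_{u_2})^d$ kills $E_k$.

The filtration in Lemma 3.1(b) has at most $d$ nonzero graded pieces. It follows that $T_f^{d^2}$ kills
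$$\mathrm{Hom}(\mathrm{CT}(T_UA_k),C_k)=\mathrm{Hom}(j^*T_UA_k,\,i_P\tau_k).$$

Finally, let $E=\mathrm{Hom}(j^*T_UA^\circ,i_P\tau^\circ)$. This is a finitely generated $\mathfrak o$-module, because the source is compact and the target is admissible. The quotient $E/\ell^kE$ embeds in the group just displayed. Thus $T_f^{d^2}E\subset\bigcap_k\ell^kE=0$. By compactness, $E\otimes\Lambda=\mathrm{Hom}(T_UA,j_*i_P\tau)$, and the proposition follows. ∎

## 4. Proof of Theorem C

Assume that $S$ preserves $\mathfrak z$ and that $\Pi=i_P\tau$ is irreducible. We derive a contradiction. All coefficients are now in $\Lambda$.

### Step 1. An involution

Let $\mathfrak m\subset\mathcal Z$ be the ideal of functions vanishing at $x$. Let $\overline X\subset X$ be the subscheme defined by $\mathfrak m^4$. The orbit of $x$ is the unique closed orbit in $\overline X$, so every nonempty closed invariant subset of $\overline X$ contains $x$.

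By linear reductivity, the equivariant maps $\overline X\to\mathrm{Hom}(U,U')$ form the finite-dimensional space $\mathrm{Mor}(U,U')/\mathfrak m^4\mathrm{Mor}(U,U')$. Evaluation at $x$ maps this space onto $\mathrm{Hom}_S(U,U')$.

Let $\kappa$ be the Killing form of $\widehat{\mathfrak g}$, and put $\zeta=d\nu(1)$. Then $\zeta$ spans $\mathfrak z$, and $\kappa(\zeta,\zeta)\neq0$. Let $e_0$ be the orthogonal projector of $\widehat{\mathfrak g}$ onto $\mathfrak z$. By hypothesis, $e_0$ commutes with $S$.

Idempotents lift along surjections of finite-dimensional algebras. So there is $f\in\mathrm{Mor}(\widehat{\mathfrak g},\widehat{\mathfrak g})$ with $f(x)=e_0$ whose restriction to $\overline X$ is idempotent. Let $\mathcal L$ be the image of this idempotent, an equivariant vector bundle on $\overline X$.

At $x$, the bundle $\mathcal L$ has rank one and $\kappa:\mathcal L\otimes\mathcal L\to\mathcal O_{\overline X}$ is an isomorphism. The locus where this fails is closed and invariant, hence empty.

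Let $\mathcal C$ be the full subcategory of the homotopy category of $\mathcal D_G(\Lambda)$ consisting of the objects killed by $\mathfrak m^4$. It is stable under shifts, summands and Hecke functors. On $\mathcal C$ the transformation $T_f$ is idempotent. Let $D$ be the summand of $T_{\widehat{\mathfrak g}}$ that it cuts out.

The isomorphism $\mathcal L^{\otimes2}\cong\mathcal O_{\overline X}$ gives $D^2\cong\mathrm{id}$. Thus $D$ is an autoequivalence of $\mathcal C$. As a summand of an exact functor, it commutes with shifts and preserves exact triangles with vertices in $\mathcal C$.

### Step 2. A factorization of a central element

Identify $T_xX$ with $\widehat{\mathfrak g}^{\,r}$ by right translation. The tangent space to the orbit consists of the vectors $(\xi-\mathrm{Ad}(x_a)\xi)_a$. Consider the $S$-equivariant linear map
$$T_xX\to\widehat{\mathfrak g},\qquad(\xi_a)_a\mapsto e_0\xi_1 .$$
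It kills the tangent space to the orbit, because $\mathrm{Ad}(x_1)$ fixes $\zeta$ and preserves $\kappa$. It sends the derivative of $u\mapsto t_ux$ at $u=1$ to $\zeta$.

Let $\mathcal I$ be the ideal of the orbit. The map above defines an element of $(\mathcal I/\mathcal I^2\otimes\widehat{\mathfrak g})^{\widehat G}$. Lift it to $s\in(\mathcal I\otimes\widehat{\mathfrak g})^{\widehat G}$, and put $z=\kappa(fs,fs)\in\mathcal Z$. Then
$$z(t_ux)=\kappa(\zeta,\zeta)(u-1)^2+O\big((u-1)^3\big).\tag{4.1}$$

The section $fs$ of $\mathcal L$ and the functional $\kappa(fs,-)$ on $\mathcal L$ give natural transformations on $\mathcal C$:
$$a:\mathrm{id}\to D,\qquad b:D\to\mathrm{id},\qquad ba=z.\tag{4.2}$$
For $B\in\mathcal C$, the map $b_B$ is $D(a_B)$ followed by the isomorphism $D^2B\cong B$. Hence
$$a_B=0\iff b_B=0.\tag{4.3}$$

### Step 3. Both transformations vanish on $j_*\Pi$

Put $B=j_*\Pi$. It lies in $\mathcal C$ by (3.2).

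Let $A$ be compact with $j^*A=0$. The form $\kappa$ makes $T_{\widehat{\mathfrak g}}$ self-adjoint, so
$$\mathrm{Hom}(A,T_{\widehat{\mathfrak g}}B)\cong\mathrm{Hom}(T_{\widehat{\mathfrak g}}A,B).$$
Under this isomorphism $T_f$ corresponds to $T_{f^t}$, where $f^t$ is the transpose of $f$. The value $f^t(x)=e_0$ factors through the trivial representation $\mathfrak z$ of $\widehat M$. By Proposition 3.3, $T_f$ is nilpotent on the left side. It is also idempotent, so $\mathrm{Hom}(A,DB)=0$.

Apply this to the cone of $j_!j^*A_1\to A_1$, for every compact $A_1$. We conclude that
$$DB\cong j_*\Pi',\qquad\text{where }\Pi'=j^*DB .$$
Since $D$ and $j_*$ are fully faithful,
$$\mathrm{End}(\Pi')=\Lambda,\qquad\mathrm{Hom}(\Pi',\Pi'[i])=0\quad(i<0).\tag{4.4}$$

Let $K$ be a compact open pro-$p$ subgroup. The complex $(\Pi')^K$ is a summand of
$$R\mathrm{Hom}\big(j^*T_{\widehat{\mathfrak g}}\,j_!\,\text{c-Ind}_K^{G(F)}\Lambda,\ \Pi\big).$$
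The source is compact and $\Pi$ is admissible, so $(\Pi')^K$ has finite-dimensional total cohomology.

Suppose that $a_B\ne0$. By (4.3), $a_B$ and $b_B$ give nonzero maps $\Pi\to\Pi'$ and $\Pi'\to\Pi$. By (4.4), the Bernstein centre acts on $\Pi'$ through a character, which must then be that of $\Pi$. Since $i_P\tau$ is irreducible, every irreducible subquotient of $H^*(\Pi')$ is isomorphic to $\Pi$. Taking $K$ with $\Pi^K\ne0$, we see that $H^*(\Pi')$ has finite length.

Let $i_0\le i_1$ be the extreme degrees in which $\Pi'$ has cohomology. There is a nonzero map
$$H^{i_1}(\Pi')\twoheadrightarrow\Pi\hookrightarrow H^{i_0}(\Pi').$$
It gives a nonzero morphism $\Pi'\to\Pi'[i_0-i_1]$. By (4.4), we have $i_0=i_1$ and this morphism is a scalar. Hence $\Pi'$ is a shift of $\Pi$. The shift is zero, because there are nonzero maps in both directions.

Now $a_B$ and $b_B$ are isomorphisms by Schur's lemma. But their composite is $z(x)=0$. This contradiction shows that
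$$a_{j_*\Pi}=0,\qquad b_{j_*\Pi}=0.\tag{4.5}$$

### Step 4. Infinitesimal deformations

Let $\tau^{(m)}$ be $\tau\otimes\chi_u$ with coefficients in $\Lambda[u]/(u-1)^m$, and put $\Pi_m=i_P\tau^{(m)}$.

Formula (3.2) holds for every $u\in\Lambda^\times$. It therefore holds for the universal twist over $\Lambda[u^{\pm1}]$, and hence for $\Pi_m$. So $B_m=j_*\Pi_m$ lies in $\mathcal C$ for $m\le4$, and (4.1) gives
$$z\ne0\ \text{ on }\ B_4.\tag{4.6}$$

We claim that $\Pi_2\cong\Pi\oplus\Pi$. By the geometric lemma, $r_P\Pi$ has length two, with constituents $\tau$ and $w\tau\cong\tau$. It is not split, because $\mathrm{Hom}(r_P\Pi,\tau)=\mathrm{End}(\Pi)=\Lambda$.

Since $\tau$ is supercuspidal and the split centre of $M$ has rank one, $\mathrm{Ext}^1_{M(F)}(\tau,\tau)$ is a line, spanned by the class of $\tau^{(2)}$. Thus $r_P\Pi\cong\tau^{(2)}$. It follows that $\mathrm{Hom}(\Pi,\Pi_2)=\mathrm{End}(\tau^{(2)})$ has dimension two. Since $\Pi_2$ has length two, the claim follows.

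By (4.5), $a_{B_2}=0$ and $b_{B_2}=0$. Consider the exact triangle
$$B_2\xrightarrow{\ \iota\ }B_4\xrightarrow{\ \mathrm{pr}\ }B_2,$$
where $\iota$ is multiplication by $(u-1)^2$. We have $D(\mathrm{pr})\,a_{B_4}=a_{B_2}\,\mathrm{pr}=0$. Hence $a_{B_4}=D(\iota)\,a'$ for some $a':B_4\to DB_2$. On $B_4$ we then have
$$z=b_{B_4}a_{B_4}=b_{B_4}D(\iota)\,a'=\iota\,b_{B_2}\,a'=0 .$$
This contradicts (4.6) and proves Theorem C. ∎

## 5. Proof of Theorem B

Now $G$ is again $\mathrm{Sp}_{2n}$ or a quasi-split $\mathrm{SO}_{2n}$. We use the following parts of the classification of Arthur and Mœglin.

**(A1)** The representation $\mathrm{std}\circ(\phi^A_\pi)^{ss}$ is compatible with parabolic induction. That is, if $\pi$ is a subquotient of the representation induced from $\sigma\boxtimes\pi_0$ on a Levi subgroup $\mathrm{GL}_d\times G_0$, then it equals
$$\phi_\sigma^{ss}\oplus\mathrm{std}\circ(\phi^A_{\pi_0})^{ss}\oplus(\phi_\sigma^{ss})^\vee .$$
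This follows from the construction of the non-discrete packets by induction and the description of the cuspidal supports of discrete series [Mœ, X17].

**(A2)** Let $\bar\Pi_\phi$ be a discrete packet of $\theta$-orbits. The character $\sum_{[\pi]\in\bar\Pi_\phi}(\Theta_\pi+\Theta_{\pi^\theta})$ is stable. It spans the $\theta$-invariant stable virtual characters supported on the packet [A13, Mœ, Va].

**(A3)** If a discrete $\phi$ is nontrivial on $\mathrm{SL}_2$, the member of its packet attached to the trivial character is not supercuspidal. This is part of Mœglin's criterion; see [X17, Theorem 3.3].

**(A4)** Let $\pi$ be supercuspidal with $\phi^A_\pi$ trivial on $\mathrm{SL}_2$. Then $\mathrm{std}\circ\phi^A_\pi$ is a sum of distinct irreducible orthogonal representations of $W_F$. Let $\rho$ be one of them, of dimension $d$. Let $\sigma_\rho$ be the corresponding supercuspidal representation of $\mathrm{GL}_d(F)$. View $M=\mathrm{GL}_d\times G$ as a Levi subgroup of the group $G^+$ of the same type and rank $n+d$. Then $\tau=\sigma_\rho\boxtimes\pi$ is fixed by the nontrivial Weyl element, and $i_P\tau$ is irreducible.

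In (A4), the Weyl element acts on $G$ through $\theta$ when $d$ is odd. In that case $\pi^\theta\cong\pi$, because the parameter has a summand of odd dimension [X18, Theorem 3.8]. Irreducibility follows from Arthur's computation of R-groups [A13, §§6.5–6.6]: adding $\rho\oplus\rho$ replaces a factor $\mathrm O_1$ of the centralizer by $\mathrm O_3$, and leaves the component group unchanged.

We prove Theorem B by induction on $n$. If $G$ is trivial or a torus, it follows from (FS). So assume that $G$ is semisimple.

*Case 1: $\pi$ is not supercuspidal.* The result follows from (FS), (A1) and the induction hypothesis.

*Case 2: $\pi$ is supercuspidal and $\phi^A_\pi$ is nontrivial on $\mathrm{SL}_2$.* Decompose the stable character in (A2) according to the value of $\mathrm{std}\circ\varphi_{\pi'}$ on its constituents $\pi'$. Each part is $\theta$-invariant by (FS) and stable by (H1). By (A2) there is only one part. So $\mathrm{std}\circ\varphi_{\pi'}$ is constant on the packet. By (A3), Case 1 applies to one of its members.

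*Case 3: $\pi$ is supercuspidal and $\phi^A_\pi$ is trivial on $\mathrm{SL}_2$.* Take $\rho$ and $\tau$ as in (A4). By (FS), the resulting parameter $\varphi$ of $G^+$ satisfies
$$\mathrm{std}\circ\varphi=\rho\oplus(\mathrm{std}\circ\varphi_\pi)\oplus\rho^\vee .$$
The line $\mathfrak z$ is spanned by the endomorphism acting on these three summands by $1,0,-1$.

Suppose that $\rho$ does not occur in $\mathrm{std}\circ\varphi_\pi$. Then the $\rho$-isotypic part of $\mathrm{std}\circ\varphi$ is $\rho\oplus\rho^\vee=\rho\otimes E$, with $\dim E=2$. Since $\rho$ is orthogonal, the induced form on $E$ is symmetric, and $\mathfrak z=\mathfrak{so}(E)$.

The centralizer $S$ preserves $\rho\otimes E$ and its orthogonal complement. It acts on $\rho\otimes E$ through $\mathrm O(E)$, so it preserves $\mathfrak z$. By Theorem C, $i_P\tau$ is reducible. This contradicts (A4).

Thus every irreducible summand of $\mathrm{std}\circ\phi^A_\pi$ occurs in $\mathrm{std}\circ\varphi_\pi$. These summands are distinct, and the two semisimple representations have the same dimension. They are therefore isomorphic. ∎

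## 6. Proof of Theorem A for the quasi-split group

We begin with a standard fact, valid for every reductive group.

**Lemma 6.1.** A bounded parameter $\phi$ is determined up to conjugacy by $\phi^{ss}$.

*Proof.* The equation $\phi^{ss}(w)=\phi(w,1)\phi(1,d_w)$ is the unique decomposition of $\phi^{ss}(w)$ into commuting elliptic and hyperbolic parts. So $\phi^{ss}$ determines $\phi|_{W_F}$ and the restriction of $\phi$ to the diagonal torus of $\mathrm{SL}_2$. Two homomorphisms from $\mathrm{SL}_2$ to the reductive centralizer of $\phi(W_F)$ that agree on this torus are conjugate in that centralizer, by the theorem of Malcev and Kostant. ∎

We say that a tempered representation of $H(F)$ *lies above* a class $[\phi_0]\in\Phi(G)/\theta$ if the constituents of its restriction to $G(F)$ belong to Arthur's packet for $[\phi_0]$. Every irreducible tempered representation lies above a unique class.

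**Lemma 6.2.** If $\pi$ lies above $[\phi_0]$, there is a unique $\phi_\pi\in\Phi(H)$ with $\phi_\pi^{ss}=\varphi_\pi$. Moreover $\mathbf p\circ\phi_\pi\in[\phi_0]$.

*Proof.* By (FS) and Theorem B, $\mathrm{std}\circ\mathbf p\circ\varphi_\pi\cong\mathrm{std}\circ\phi_0^{ss}$. Isomorphic semisimple orthogonal representations are conjugate under the full orthogonal group. So we can choose a representative $\phi_0$ of $[\phi_0]$ with $\phi_0^{ss}=\mathbf p\circ\varphi_\pi$.

The kernel of $\widehat H\to\widehat G$ is a central torus. Hence $\phi_0|_{\mathrm{SL}_2}$ has a unique lift $\vartheta:\mathrm{SL}_2\to\widehat H$. Put
$$\phi(w)=\varphi_\pi(w)\,\vartheta(d_w)^{-1}.$$
This element lifts $\phi_0(w,1)$. By uniqueness of $\vartheta$, it centralizes the image of $\vartheta$. Therefore $(w,g)\mapsto\phi(w)\vartheta(g)$ is a parameter. It lifts $\phi_0$ and has semisimplification $\varphi_\pi$.

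Let $\widehat H\to\mathbb G_m$ be dual to the inclusion of the scalars in $H$. Then $\widehat H\to\widehat G\times\mathbb G_m$ is an isogeny. The image of our parameter in the first factor is $\phi_0$, which is bounded. By (FS), its image in the second factor corresponds to the unitary character by which scalars act on $\pi$. So the parameter is bounded. Uniqueness is Lemma 6.1. ∎

By (FS) and uniqueness, $\pi\mapsto\phi_\pi$ commutes with $\theta$ and with unitary twists. Moreover, $\pi$ is a discrete series exactly when the constituents of $\pi|_{G(F)}$ are. This holds exactly when $\phi_0$ is discrete, or equivalently when $\phi_\pi$ is discrete.

Let $\Omega$ be the group of unitary characters of $H(F)/G(F)$. We use Xu's results in the following form [X18, §2.2, Corollary 4.2, Theorem 4.6, Corollary 4.8]; see also [X25, §2.1].

**(X1)** The $\theta$-orbits of representations above $[\phi_0]$ are partitioned into finite packets $\bar\Pi$, which $\Omega$ permutes transitively. The group $\Omega$ also acts transitively on the nonempty set of classes in $\Phi(H)/\theta$ above $[\phi_0]$. The two actions have the same stabilizer.

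**(X2)** The character $\Theta_{\bar\Pi}=\sum_{[\pi]\in\bar\Pi}(\Theta_\pi+\Theta_{\pi^\theta})$ is stable. It spans the $\theta$-invariant stable virtual characters supported on $\bar\Pi$.

**(X3)** If $\pi$ and $\phi\in\Phi(H)$ both lie above $[\phi_0]$, then $\pi^\theta\cong\pi$ if and only if $\phi^\theta=\phi$.

*Matching packets with parameters.* Decompose $\Theta_{\bar\Pi}$ according to the $\theta$-orbit of $\phi_\pi$. Each part is $\theta$-invariant, and it is stable by (H1) and Lemma 6.1. By (X2) there is only one part.

We obtain a map $\bar\Pi\mapsto[\phi]$ from the packets above $[\phi_0]$ to the classes of parameters above $[\phi_0]$. It is $\Omega$-equivariant, so it is bijective by (X1). Consequently, the union of the orbits in $\bar\Pi$ is exactly $\Pi_\phi(H)\cup\Pi_{\phi^\theta}(H)$.

*Removing $\theta$.* If $\phi^\theta\ne\phi$, each orbit in $\bar\Pi$ has exactly one member in $\Pi_\phi(H)$. If $\phi^\theta=\phi$, each orbit is a singleton by (X3). In both cases $\Pi_\phi(H)\to\bar\Pi$ is bijective, and
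$$\Theta_{\bar\Pi}=\Theta_\phi+\Theta_{\phi^\theta}.$$
By (H1), $\Theta_\phi$ is stable.

*The basis property.* Let $\Theta$ be a stable tempered virtual character. By (H1), we may assume that it is supported on a single $\Pi_\phi(H)$. By (X2), $\Theta+\Theta^\theta$ is a multiple of $\Theta_\phi+\Theta_{\phi^\theta}$. If $\phi^\theta\ne\phi$, compare the parts supported on $\Pi_\phi(H)$. If $\phi^\theta=\phi$, then $\Theta^\theta=\Theta$ by (X3). In either case $\Theta$ is a multiple of $\Theta_\phi$.

This proves Theorem A for $H'=H$.

Every Levi subgroup $L$ of $H$ is a product of general linear groups and a smaller group of the same type as $H$. So part 1, the stability of the $\Theta_\phi$, and the basis property also hold for $L$.

Suppose that $\phi$ comes from a parameter $\phi_L$ of a Levi subgroup $L$. The induced character $i_L\Theta_{\phi_L}$ is stable and has positive coefficients. By (FS) it is supported on $\Pi_\phi$. Hence
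$$\Theta_\phi\ \text{ is a positive multiple of }\ i_L\Theta_{\phi_L}.\tag{6.1}$$
The same holds with $H$ replaced by any of its Levi subgroups.

## 7. Proof of Theorem A for inner forms

Let $L$ be a Levi subgroup of $H$, possibly $H$ itself, and let $L'$ be an inner twist of $L$. The centre of $L$ is connected, so $L'$ is an extended pure inner form. Write $SD(L')$ for the space of stable tempered virtual characters.

We use the following facts from harmonic analysis [A93, A96, Ro]; see also [Va]. Inner products are taken with a fixed unitary central character.

**(E1)** For the elliptic inner product, a discrete series character has norm one and is orthogonal to every other irreducible tempered character.

**(E2)** On the elliptic set, averaging over stable conjugacy classes is an orthogonal projection $\mathrm{Av}$. It takes tempered virtual characters to restrictions of elements of $SD(L')$.

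**(E3)** The rule $(\mathrm{Tr}\,\Theta)(\gamma')=e(L')\Theta(\gamma)$ defines a surjection $\mathrm{Tr}:SD(L)\to SD(L')$. It commutes with induction from Levi subgroups that transfer to $L'$. It kills characters induced from the other Levi subgroups.

**(E4)** Let $c_0(\Theta)$ be the constant term of the local character expansion at $1$. For a discrete series $\pi$ of $L'(F)$, the number $c_0(\Theta_\pi)$ is real and nonzero, with sign $(-1)^{r(L')}$. Here $r$ denotes the semisimple $F$-rank.

The term $c_0$ is the homogeneous part of degree zero of the expansion, and it can be read off on any maximal torus. So it is preserved by $\mathrm{Av}$, and
$$c_0(\mathrm{Tr}\,\Theta)=e(L')c_0(\Theta),\qquad e(L')=(-1)^{r(L)-r(L')}.\tag{7.1}$$

For $\phi\in\Phi(L)$ put $\Theta'_\phi=\mathrm{Tr}\,\Theta_\phi$. By (H2), all its constituents have Fargues–Scholze parameter $\phi^{ss}$. By Lemma 6.1 and (E3),
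$$\text{the nonzero }\Theta'_\phi\text{ have disjoint supports and form a basis of }SD(L').\tag{7.2}$$
If $\phi$ is not discrete, then $\Theta'_\phi$ vanishes on the elliptic set, by (6.1).

*Existence of parameters.* Let $\pi$ be a discrete series of $L'(F)$. By (E4), $\mathrm{Av}\,\Theta_\pi\ne0$. Hence
$$\langle\mathrm{Av}\,\Theta_\pi,\Theta_\pi\rangle=\|\mathrm{Av}\,\Theta_\pi\|^2\neq0 .$$
By (E2) and (7.2), $\mathrm{Av}\,\Theta_\pi$ is the restriction of a combination of the $\Theta'_\phi$ with $\phi$ discrete. By (E1), $\pi$ occurs in one of them. So $\varphi_\pi=\phi^{ss}$ for a discrete bounded $\phi$.

Every other irreducible tempered representation is a summand of a representation induced from a discrete series of a proper Levi subgroup. Apply the preceding argument to that Levi subgroup and use (FS). The parameter of the representation is then $\phi^{ss}$ for a bounded $\phi$ that is not discrete.

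Together with Lemma 6.1, this proves the existence and uniqueness of $\phi_\pi$ and the criterion for discreteness. Compatibility with twists follows from (FS).

*Discrete packets.* Let $\phi$ be discrete. We now know that every constituent of $\Theta'_\phi$ is a discrete series, and that every $\pi\in\Pi_\phi(L')$ occurs in it. Let $m(\pi)$ be the coefficient of $\Theta_\pi$.

By (E1), the characters $\Theta'_\phi$ for distinct discrete $\phi$ are orthogonal. Hence, on the elliptic set,
$$\mathrm{Av}\,\Theta_\pi=\frac{\overline{m(\pi)}}{\|\Theta'_\phi\|^2}\,\Theta'_\phi .$$
Apply $c_0$, as in Shahidi's argument relating stable coefficients to formal degrees [Sh]. By (E4) and (7.1), both $c_0(\Theta_\pi)$ and $c_0(\Theta'_\phi)$ are nonzero with sign $(-1)^{r(L')}$. Thus $m(\pi)>0$.

*Tempered packets.* Let $\phi\in\Phi(H)$ come from a discrete parameter $\phi_L$ of a Levi subgroup $L$. Then $\phi$ is relevant for $H'$ exactly when $L$ transfers to a Levi subgroup $L'$ of $H'$.

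If $\phi$ is not relevant, then $\Theta'_\phi=0$ by (6.1) and (E3). If $\phi$ is relevant, then $\Theta'_\phi$ is a positive multiple of $i_{L'}\Theta'_{\phi_L}$. In that case it is nonzero, and its nonzero coefficients are positive.

It remains to show that every $\pi\in\Pi_\phi(H')$ occurs in $\Theta'_\phi$. Write $\pi$ as a summand of $i_{L_1'}\sigma$, with $\sigma$ a discrete series of a Levi subgroup $L_1'$. The stable character $i_{L'_1}\Theta'_{\phi_\sigma}$ contains $\pi$, by positivity of the coefficients. All its constituents have parameter $\phi^{ss}$. By (7.2), it is a multiple of $\Theta'_\phi$.

Therefore $\Pi_\phi(H')$ is exactly the support of $\Theta'_\phi$. In particular it is finite, and it is nonempty exactly when $\phi$ is relevant. The identity in part 3 is the definition of $\Theta'_\phi$. Its coefficients are unique by linear independence of characters, and the basis assertion is (7.2). This completes the proof of Theorem A. ∎

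## References

[A93] J. Arthur, *On elliptic tempered characters*, Acta Math. 171 (1993).

[A96] J. Arthur, *On local character relations*, Selecta Math. 2 (1996).

[A13] J. Arthur, *The endoscopic classification of representations: orthogonal and symplectic groups*, AMS Colloq. Publ. 61, 2013.

[BG] A. Braverman, D. Gaitsgory, *Geometric Eisenstein series*, Invent. Math. 150 (2002).

[CF] S. Cotner, T. Feng, *Local Langlands functoriality for Yu's supercuspidals II: Fargues–Scholze's parametrization*, arXiv:2609.16387.

[DHKZ] P. Daniels, P. van Hoften, D. Kim, M. Zhang, *Igusa stacks and the cohomology of Shimura varieties II*, arXiv:2603.24921.

[FS] L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.

[GT] W. T. Gan, S. Takeda, *The local Langlands conjecture for GSp(4)*, Ann. of Math. 173 (2011).

[Ham] L. Hamann, *Compatibility of the Fargues–Scholze and Gan–Takeda local Langlands*, arXiv:2109.01210.

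[Han] D. Hansen, *Excursion operators and the stable Bernstein center*, preprint.

[HHS] L. Hamann, D. Hansen, P. Scholze, *Geometric Eisenstein series I: finiteness theorems*, arXiv:2409.07363.

[HKW] D. Hansen, T. Kaletha, J. Weinstein, *On the Kottwitz conjecture for local shtuka spaces*, Forum Math. Pi 10 (2022).

[Mas] K. Masuzawa, *Correspondence of discrete series representations of GSp(2n) and its inner form*, arXiv:2606.04760.

[Mœ] C. Mœglin, *Paquets stables des séries discrètes accessibles par endoscopie tordue; leur paramètre de Langlands*, Contemp. Math. 614 (2014).

[Pe] H. Peng, *Fargues–Scholze parameters and torsion vanishing for special orthogonal and unitary groups*, preprint, 2025.

[Ri] R. W. Richardson, *Conjugacy classes of n-tuples in Lie algebras and algebraic groups*, Duke Math. J. 57 (1988).

[Ro] J. Rogawski, *An application of the building to orbital integrals*, Compositio Math. 42 (1980/81).

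[Sh] F. Shahidi, *A proof of Langlands' conjecture on Plancherel measures; complementary series for p-adic groups*, Ann. of Math. 132 (1990).

[SW] X. Shen, P. Wu, *On p-adic uniformization of Shimura varieties*, arXiv:2611.40550.

[Va] S. Varma, *Some comments on stable distributions*, preprint.

[Vi] M.-F. Vignéras, *Représentations ℓ-modulaires d'un groupe réductif p-adique avec ℓ ≠ p*, Progr. Math. 137, 1996.

[X17] B. Xu, *On the cuspidal support of discrete series for p-adic quasisplit Sp(N) and SO(N)*, Manuscripta Math. 154 (2017).

[X18] B. Xu, *L-packets of quasisplit GSp(2n) and GO(2n)*, Math. Ann. 370 (2018); arXiv:1503.04897.

[X25] B. Xu, *Global L-packets of quasisplit GSp(2n) and GO(2n)*, arXiv:2103.15300.
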